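\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[top=22mm, bottom=23mm, left=22mm, right=22mm]{geometry}
\usepackage[bookmarks=false,hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\ex{\mathrm{ex}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}

\title{An improved exponent for the Tur\'an number of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An old problem of Erd\H os asks for the Tur\'an number of the $d$-dimensional hypercube $Q_d$. The known upper bounds, the strongest of which is due to Janzer and Sudakov, all have the form $n^{2-(1+o(1))/d}$ as $d\to\infty$, while random graphs give the lower bound $\Omega(n^{2-2/d})$. We obtain the first improvement of the constant in the exponent, by proving that $\ex(n,Q_d)=O_d(n^{2-\frac{5}{4d}+\frac{1}{d^{3/2}}})$. This is stronger than the Janzer--Sudakov bound for every $d\geq 24$. The proof works at densities where almost all homomorphic copies of $Q_d$ are degenerate even in a random graph. It applies to a wider class of $d$-regular graphs, which includes the middle layer graphs.
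\end{abstract}

\section{Introduction}

The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $H$-free graph on $n$ vertices. Its order of magnitude is unknown for most bipartite graphs $H$. A classical test case, raised by Erd\H os \cite{Erd64} in 1964, is the hypercube $Q_d$. This graph has vertex set $\{0,1\}^d$, and its edges are the pairs at Hamming distance one.

Erd\H os and Simonovits \cite{ES70} showed that $\ex(n,Q_3)=O(n^{8/5})$. For general $d$, the deletion method gives $\ex(n,Q_d)=\Omega(n^{2-2/d})$. In the other direction, F\"uredi \cite{Fur91} and Alon, Krivelevich and Sudakov \cite{AKS03} proved that $\ex(n,H)=O(n^{2-1/d})$ whenever $H$ is bipartite and all degrees in one of its parts are at most $d$. Conlon and Lee \cite{CL21} conjectured that this exponent can be lowered whenever $H$ contains no $K_{d,d}$, and Sudakov and Tomon \cite{ST20} obtained the bound $o(n^{2-1/d})$ for all such graphs. For hypercubes, the conjecture was confirmed by the following result, which to our knowledge has remained the best bound for all $d\geq 4$.

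\begin{theorem}[Janzer--Sudakov \cite{JS24}] \label{thm:JS}
For every $d\geq 3$,
$$\ex(n,Q_d)=O_d\left(n^{2-\frac{1}{d-1}+\frac{1}{(d-1)2^{d-1}}}\right).$$
\end{theorem}

Baek, Conlon and Lee \cite{BCL25} extended Theorem \ref{thm:JS} to a large family of incidence graphs, with the same exponent in the case of the cube. This exponent marks a natural barrier. A random graph of density $p$ has about $n^{2^d}p^{d2^{d-1}}$ copies of $Q_d$. It also receives about $n(pn)^{2^{d-1}}$ homomorphisms from $Q_d$ whose image is a star. The two quantities coincide precisely at the density in Theorem \ref{thm:JS}, and below it the stars dominate. Hence no argument which shows that a typical homomorphism is injective can do better.

All the upper bounds above have exponent $2-(1+o(1))/d$ as $d\to\infty$, so one is led to the following question.

\begin{question} \label{q:constant}
Is there an absolute constant $c>1$ such that $\ex(n,Q_d)=O_d(n^{2-c/d})$ for all sufficiently large $d$?
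\end{question}

Our main result shows that every $c<5/4$ has this property.

\begin{theorem} \label{thm:cube}
For every $d\geq 3$,
$$\ex(n,Q_d)=O_d\left(n^{2-\frac{5}{4d}+\frac{1}{d^{3/2}}}\right).$$
\end{theorem}

We have $\frac{5}{4d}-\frac{1}{d^{3/2}}>\frac{1}{d-1}$ for all $d\geq 24$, so Theorem \ref{thm:cube} improves Theorem \ref{thm:JS} in this range. For smaller $d$ the earlier bounds are stronger. The lower bound shows that no $c>2$ works in Question \ref{q:constant}. We have not been able to close the gap between $5/4$ and $2$.

The proof uses only a few symmetry and expansion properties of the cube, which are listed in Definition \ref{def:foldable}. Here is a second family that has them.

\begin{definition}
For $d\geq 3$, the \emph{middle layer graph} $M_d$ has as its vertices the subsets of $[2d-1]$ of size $d-1$ or $d$. Two sets are adjacent if one is a proper subset of the other.
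\end{definition}

The graph $M_d$ is a $d$-regular bipartite Kneser graph, and the bound given for it in \cite{JS24,BCL25} has an exponent slightly larger than $2-\frac{1}{d-1}$. We improve this too for all $d\geq 24$.

\begin{theorem} \label{thm:middle}
For every $d\geq 3$, we have $\ex(n,M_d)=O_d\big(n^{2-\frac{5}{4d}+\frac{1}{d^{3/2}}}\big)$.
\end{theorem}

In Section \ref{sec:proofs} we describe the method, prove a general theorem and deduce Theorems \ref{thm:cube} and \ref{thm:middle} from it. Section \ref{sec:remarks} discusses what remains open.

\section{Tur\'an numbers of foldable graphs} \label{sec:proofs}

\subsection{Outline of the method and some preliminaries} \label{sec:outline}

We begin with an informal description, on which the proofs do not rely. Janzer and Sudakov show that if many homomorphisms $Q_d\to G$ identify two vertices, then many of them collapse a whole part of $Q_d$. They do this by repeatedly applying the Cauchy--Schwarz inequality across reflections of the cube. We use the same reflections, but in order to avoid the stars we count only homomorphisms whose fibres have size at most $t$, where $t$ is of order $\sqrt d$. One reflection at most doubles the size of a fibre. The task is therefore to show that maps with a fibre of size between $t$ and $2t$ are negligible.

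Suppose that $G$ has density $n^{-\alpha}$. For each induced subgraph of $Q_d$, divide the number of these homomorphisms by a factor $n$ for every vertex and a factor $n^{-\alpha}$ for every edge, and consider the largest of the resulting ratios. If a set $P$ is mapped to one vertex $z$, we may fix $z$ and delete $P$. This multiplies the ratio by at least $n^{|P|-1-\alpha d|P|}$. So large fibres are negligible when $\alpha$ is a little below $1/d$, which is not good enough.

The deletion has wasted some information: every neighbour of $P$ is mapped into $N(z)$. We keep this information by attaching $z$ as a \emph{root} to each of these neighbours. In a $Q_d$-free graph, each new root typically multiplies the exponent in the number of possible images of a vertex by $1-1/d$, and this is an additional gain. However, later reflections spread the roots over the cube, so they can accumulate. We must therefore let the normalisation of an edge depend on the numbers of roots at its ends.

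Say that a vertex with $n^\ell$ possible images contributes a factor $n^{-g(\ell)/d}$ for each edge containing it, so that $\alpha=2g(1)/d$. Suppose that the vertices of $P$ have $n^x$ possible images and their neighbours have $n^\ell$. To first order, deleting $P$ and attaching the roots increases the exponent of the ratio by
$$x-g(x)-g(\ell)+\ell(1-g'(\ell))$$
for each vertex of $P$. For $g(\ell)=\frac14+\frac{\ell}{2}-\frac{1}{8\ell}$, this equals $\frac x2+\frac1{8x}-\frac12\geq 0$. At $\ell=1/2$ the last term vanishes, so from then on no more roots are needed. The constant in Theorem \ref{thm:cube} is $2g(1)=5/4$.

We now make the effect of a root precise. For the rest of this subsection, $H$ is a $d$-regular bipartite graph with $h$ vertices, $d\geq 2$, and $\theta=1-1/d$. The embedding argument in the next lemma goes back to F\"uredi \cite{Fur91}; see also \cite{AKS03}.

\begin{lemma} \label{lem:peeling}
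There is a constant $T=T(H)\geq 1$ with the following property. If $G$ is $H$-free and $W\subset V(G)$, then there are sets $W_z\subset W\cap N(z)$, for $z\in V(G)$, such that $|W_z|\leq T|W|^{\theta}$ for every $z$, and each $x\in W$ lies in $W_z$ for all but at most $T$ of its neighbours $z$.
\end{lemma}

\begin{proof}
Choose $T\geq h$ with $h(d/T)^d<\binom{h}{d}^{-1}$. Start with $W'=W$ and $V'=V(G)$, and perform the following operations for as long as possible.
\begin{itemize}
\item If $z\in V'$ has at most $T|W|^\theta$ neighbours in $W'$, set $W_z=N(z)\cap W'$ and remove $z$ from $V'$.
\item If $x\in W'$ has at most $T$ neighbours in $V'$, remove $x$ from $W'$.
\end{itemize}
If both sets become empty, we are done, since $x\in W_z$ for every neighbour $z$ that left $V'$ before $x$ left $W'$.

Otherwise both sets are non-empty at the end. Every $x\in W'$ then has more than $T$ neighbours in $V'$, and $\sum_{x\in W'}|N(x)\cap V'|\geq T|V'||W'|^\theta$. Using $\binom ad\geq (a/d)^d$ for $a\geq d$ and convexity, we get
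$$\sum_{x\in W'}\binom{|N(x)\cap V'|}{d}\geq |W'|\left(\frac{T|V'||W'|^\theta}{d|W'|}\right)^d=\left(\frac{T|V'|}{d}\right)^d.$$
Call a $d$-subset of $V'$ \emph{poor} if it has fewer than $h$ common neighbours in $W'$. Poor sets contribute at most $h|V'|^d$ to the sum. So for some $x\in W'$, the proportion of $d$-subsets of $N(x)\cap V'$ that are poor is less than $\binom hd^{-1}$. By averaging, some $h$-subset $Y$ of $N(x)\cap V'$ has no poor subset. Map one part of $H$ injectively into $Y$. Each vertex of the other part then has at least $h$ possible images, so we can complete a copy of $H$ greedily. This is a contradiction.
\end{proof}

\begin{lemma} \label{lem:typical}
Let $G$ be an $n$-vertex $H$-free graph. For each $x\in V(G)$, one can declare certain subsets of $N(x)$ to be \emph{typical for $x$} in such a way that the following hold.
\begin{enumerate}
\item[(T1)] The empty set is typical for $x$, and so is every subset of a set that is typical for $x$.
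\item[(T2)] Every set of size $j$ is typical for at most $j!\,T^jn^{\theta^j}$ vertices.
\item[(T3)] If $U$ is typical for $x$, then $U\cup\{z\}$ is typical for $x$ for all but at most $2^{|U|}T$ vertices $z\in N(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $W\subset V(G)$, fix sets $W_z$ as in Lemma \ref{lem:peeling}. Define $L(\emptyset)=V(G)$ and, recursively,
$$L(U)=\bigcup_{z\in U}L(U\setminus\{z\})_z.$$
By induction, $|L(U)|\leq j!\,T^jn^{\theta^j}$ whenever $|U|=j$. Declare $U$ typical for $x$ if $x\in L(U')$ for all $U'\subset U$. Since $L(\{z\})\subset N(z)$, such a set lies in $N(x)$. Properties (T1) and (T2) are immediate. For (T3), the vertices $z\in U$ cause no problem. For each $U'\subset U$ we have $x\in L(U')$, and hence $x\in L(U')_z\subset L(U'\cup\{z\})$ for all but at most $T$ vertices $z\in N(x)\setminus U$.
\end{proof}

\subsection{The general theorem}

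The following objects are the symmetric triples of \cite{JS24} and the cut involutions of \cite{CL17}, with one extra condition.

\begin{definition}
Let $H$ be a connected bipartite graph. A \emph{fold} of $H$ is a triple $(A,B,\sigma)$ such that
\begin{itemize}
\item $\sigma$ is an automorphism of $H$ with $\sigma=\sigma^{-1}$ and $\sigma(A)=B$;
\item $A$, $B$ and the set $F$ of fixed points of $\sigma$ partition $V(H)$;
\item there are no edges between $A$ and $B$, and every vertex of $F$ has at most one neighbour in $A$.
\end{itemize}
Its \emph{folding map} $\pi:V(H)\to A\cup F$ is the identity on $A\cup F$ and equals $\sigma$ on $B$. A set $R\subset V(H)$ is \emph{intersecting} for the fold if it lies in one part of $H$ and meets both $A\cup F$ and $B\cup F$.
\end{definition}

As $H$ is connected, $F$ is non-empty, so $\sigma$ preserves the two parts of $H$. Note also that $(B,A,\sigma)$ is a fold, and that $\pi^{-1}(R)=(R\cap(A\cup F))\cup\sigma(R\cap A)$ for every $R\subset V(H)$.

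\begin{definition} \label{def:foldable}
A connected $d$-regular bipartite graph $H$ is \emph{foldable} if it has the following properties.
\begin{enumerate}
\item[(F1)] For every edge $uv$, some composition of folding maps sends $V(H)$ into $\{u,v\}$.
\item[(F2)] For every pair $R_0$ of vertices in the same part, there are sets $R_1,\dots,R_m$ with $|R_m|\geq d$ such that, for each $i<m$, the set $R_i$ is intersecting for some fold whose folding map $\pi$ satisfies $\pi^{-1}(R_i)=R_{i+1}$.
\item[(F3)] Every set $P$ contained in one part satisfies $|N(P)|\geq d|P|-\binom{|P|+1}{2}$.
\end{enumerate}
\end{definition}

Property (F1) is a form of the edge percolation of Conlon and Lee \cite{CL17}, and (F2) is a truncated form of the reflective property of Janzer and Sudakov \cite{JS24}.

\begin{theorem} \label{thm:general}
If $d\geq 3$ and $H$ is a $d$-regular foldable graph, then $\ex(n,H)=O_H\big(n^{2-\frac{5}{4d}+\frac{1}{d^{3/2}}}\big)$.
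\end{theorem}

For $d\leq 16$ this follows from the bound $O(n^{2-1/d})$ of \cite{Fur91,AKS03}, so we assume from now on that $d\geq 17$. We first fix the discrete version of the function $g$ from Section \ref{sec:outline}. Let
$$\alpha=\frac{5}{4d}-\frac1{d^{3/2}},\qquad t=\left\lfloor \tfrac32\sqrt d\right\rfloor,\qquad \ell_j=\theta^j=\left(1-\frac1d\right)^j.$$
Let $J$ be the largest integer with $\ell_J\geq 1/2$, and write $\lambda=\ell_J$. For $0\leq j\leq J$, put
$$\mu_j=\frac{\ell_j-\lambda^2/\ell_j}{2d-1},\qquad \kappa=\frac\alpha2-\mu_0,\qquad \gamma_j=\kappa+\mu_j.$$
Thus $\mu_0\geq\mu_1\geq\dots\geq\mu_J=0$ and $2\gamma_0=\alpha$. Moreover, $\mu_0\leq\frac{3}{4(2d-1)}<\frac1{2d}<\frac\alpha2$, so $\kappa>0$.

\begin{lemma} \label{lem:numbers}
These parameters satisfy the following.
\begin{enumerate}
\item[(a)] $d\mu_j-(d-1)\mu_{j+1}=\ell_j/d$ for all $0\leq j<J$.
\item[(b)] $\ell_j-d\mu_j\geq\lambda$ for all $0\leq j\leq J$.
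\item[(c)] There is $\delta=\delta(d)>0$ such that $s(\lambda-2d\kappa)-\mu_0\binom{s+1}2\geq 1+\delta$ for all integers $t<s\leq 2t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the terms involving $\lambda$ cancel because $d/\ell_j=(d-1)/\ell_{j+1}$. What remains is $\ell_j(d-(d-1)\theta)/(2d-1)=\ell_j/d$.

By (a), $d(\mu_i-\mu_{i+1})=\ell_i/d-\mu_{i+1}\leq \ell_i-\ell_{i+1}$. Summing over $j\leq i<J$ gives (b).

For (c), note that $2d\mu_0=1-\lambda^2+\mu_0$, so
$$\lambda-2d\kappa=\lambda-d\alpha+2d\mu_0=\frac1{\sqrt d}-\Big(\lambda-\frac12\Big)^2+\mu_0.$$
It therefore suffices to show, for each of the finitely many values of $s$, that
\begin{equation} \label{eqn:numbers}
\frac1s+\frac{\mu_0(s-1)}{2}+\Big(\lambda-\frac12\Big)^2<\frac1{\sqrt d}.
\end{equation}
We have $\frac32\sqrt d\leq s\leq 3\sqrt d\leq 2d$. In particular $\frac{s-1}{2d-1}\leq\frac{s}{2d}$, so the first two terms of \eqref{eqn:numbers} sum to at most $\frac1s+\frac{3s}{16d}$. This function of $s$ is convex, and its values at $\frac32\sqrt d$ and $3\sqrt d$ are $\frac{91}{96\sqrt d}$ and $\frac{86}{96\sqrt d}$. Finally, $\theta\lambda<\frac12\leq\lambda$ gives $(\lambda-\frac12)^2<\frac{1}{4(d-1)^2}<\frac{5}{96\sqrt d}$, and \eqref{eqn:numbers} follows.
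\end{proof}

For the rest of this subsection, $H$ is a $d$-regular foldable graph with $h$ vertices and parts $X_1,X_2$. Also, $G$ is an $n$-vertex $H$-free bipartite graph with parts $V_1,V_2$, in which typical sets have been chosen as in Lemma \ref{lem:typical}. For $S\subset V(H)$ and $v\in S$, we write $N_S(v)=N_H(v)\cap S$ and $d_S(v)=|N_S(v)|$.

\begin{definition} \label{def:template}
A \emph{template} $\tau$ consists of a set $S\subset V(H)$ and, for each $v\in S$, a set $U_v\subset V(G)$ of size $j(v)\leq J$. The elements of $U_v$ are the \emph{roots} of $v$. The \emph{exponent} of $\tau$ is
$$E(\tau)=\sum_{v\in S}\big(d_S(v)\gamma_{j(v)}-\ell_{j(v)}\big)=\sum_{uv\in E(H[S])}\big(\gamma_{j(u)}+\gamma_{j(v)}\big)-\sum_{v\in S}\ell_{j(v)}.$$
A \emph{realisation} of $\tau$ is a map $\varphi:S\to V(G)$ which sends $S\cap X_i$ into $V_i$ for $i=1,2$ and satisfies, for every $v\in S$,
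\begin{equation} \label{eqn:real}
U_v\cap\varphi(N_S(v))=\emptyset\qquad\text{and}\qquad U_v\cup\varphi(N_S(v))\text{ is typical for }\varphi(v).
\end{equation}
\end{definition}

Since typical sets lie in neighbourhoods, every realisation is a homomorphism from $H[S]$ to $G$. Each of its fibres $\varphi^{-1}(z)$ lies in one part of $H$.

For $R\subset S$, let $Z_m(\tau;R)$ be $n^{E(\tau)}$ times the number of realisations of $\tau$ which are constant on $R$ and whose fibres all have size at most $m$. We write $Z_m(\tau)=Z_m(\tau;\emptyset)$ and
$$Z^*=\max_\tau Z_t(\tau),$$
where the maximum is taken over the finitely many templates. The density of $G$ enters the proof only through the next lemma.

\begin{lemma} \label{lem:edge}
There is a constant $C=C(H)$ such that if $e(G)\geq Cn^{2-\alpha}$, then $Z^*>0$, and $H[S]$ has an edge for every template $\tau$ with $Z_t(\tau)=Z^*$.
\end{lemma}

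\begin{proof}
Let $K=(J!\,T^J)^h$ and $C=K+T+1$. If $H[S]$ has no edges, then $E(\tau)=-\sum_v\ell_{j(v)}$, and $Z_t(\tau)\leq K$ by (T2). Now let $\tau$ consist of a single edge with no roots, so that $E(\tau)=\alpha-2$. By (T1) and (T3), all but at most $Tn$ edges of $G$ give realisations of $\tau$. Hence $Z_t(\tau)\geq (e(G)-Tn)n^{\alpha-2}\geq C-T>K$.
\end{proof}

We can now prove the key lemma, which says that realisations with a moderately large fibre are negligible.

\begin{lemma} \label{lem:removal}
If $n$ is sufficiently large, then for every template $\tau$ and every $R\subset S$,
$$Z_{2t}(\tau;R)\leq Z_t(\tau;R)+2^{h+1}n^{-\delta}Z^*.$$
\end{lemma}

\begin{proof}
Call a realisation \emph{of type $k$} if all its fibres have size at most $2t$ and exactly $k$ of them have size greater than $t$. Let $Z^*_k$ be the maximum, over all templates $\tau$, of $n^{E(\tau)}$ times the number of realisations of type $k$. Then $Z^*_0=Z^*$. We will show that
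\begin{equation} \label{eqn:recursion}
Z_k^*\leq 2^hn^{-\delta}Z^*_{k-1}\qquad\text{for all }k\geq1.
\end{equation}
This implies that $\sum_{k\geq1}Z_k^*\leq 2^{h+1}n^{-\delta}Z^*$ for large $n$, which gives the lemma.

Fix a template $\tau$. Every realisation of type $k\geq 1$ has a fibre $P=\varphi^{-1}(z)$ with $t<|P|\leq 2t$, and there are at most $2^hn$ possible pairs $(P,z)$. Fix a pair which occurs. Let $\tau'$ be the template on $S'=S\setminus P$ obtained from $\tau$ by adding $z$ to $U_w$ for every $w\in S\cap N_H(P)$ with $j(w)<J$. By \eqref{eqn:real}, $z$ was not already a root of any such $w$.

Let $\varphi$ be a realisation of $\tau$ of type $k$ with $\varphi^{-1}(z)=P$. Then $\varphi|_{S'}$ is a realisation of $\tau'$ of type $k-1$. Indeed, $z\notin\varphi(S')$, so the first condition in \eqref{eqn:real} still holds. The second follows from (T1), because at each vertex the set required to be typical is a subset of the old one. Moreover, $\varphi|_{S'}$ determines $\varphi$. Hence \eqref{eqn:recursion} is a consequence of the following claim.

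\medskip
\noindent\emph{Claim.} $E(\tau')\geq E(\tau)+1+\delta$.

\medskip
\noindent\emph{Proof of Claim.} We use the first formula for the exponent in Definition \ref{def:template}. Let $s=|P|$. By Lemma \ref{lem:numbers}(b), removing the term of a vertex $v\in P$ changes the sum by
$$\ell_{j(v)}-d_S(v)\gamma_{j(v)}\geq \ell_{j(v)}-d\mu_{j(v)}-d\kappa\geq\lambda-d\kappa.$$
The only other terms that change are those of the vertices $w\in S\cap N_H(P)$. Let $m_w=|N_H(w)\cap P|$ and $j=|U_w|$, and let $\Delta_w$ be the change in the term of $w$. If $j=J$, then $\Delta_w=-m_w\kappa$. If $j<J$, then, using $d_S(w)\leq d$, $\gamma_j\geq\gamma_{j+1}$ and Lemma \ref{lem:numbers}(a),
\begin{align*}
\Delta_w&=\ell_j-\ell_{j+1}-m_w\gamma_j-(d_S(w)-m_w)(\gamma_j-\gamma_{j+1})\\
&\geq \frac{\ell_j}{d}-m_w\kappa-d\mu_j+(d-m_w)\mu_{j+1}\\
&=-m_w\kappa-(m_w-1)\mu_{j+1}.
\end{align*}
In both cases $\Delta_w\geq-m_w\kappa-(m_w-1)\mu_0$. This lower bound is negative for every $w\in N_H(P)$, so we may sum it over all of $N_H(P)$. We have $\sum_{w\in N_H(P)} m_w=ds$. By (F3), $\sum_{w\in N_H(P)}(m_w-1)=ds-|N_H(P)|\leq\binom{s+1}2$. Therefore
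$$E(\tau')-E(\tau)\geq s(\lambda-d\kappa)-ds\kappa-\mu_0\binom{s+1}{2}\geq 1+\delta$$
by Lemma \ref{lem:numbers}(c). This proves the claim, and with it the lemma.
\end{proof}

Given a template $\tau$ and a folding map $\pi$, let $\pi^*\tau$ be the template on $\pi^{-1}(S)$ in which $v$ has root set $U_{\pi(v)}$. The next lemma is the analogue for templates of \cite[Lemma 2.11]{JS24}. The additional difficulty is that gluing two halves may destroy typicality along $F$. We overcome it by a standard random selection argument.

\begin{lemma} \label{lem:CS}
There is a constant $C_1=C_1(H)$ with the following property. Let $\pi$ and $\bar\pi$ be the folding maps of folds $(A,B,\sigma)$ and $(B,A,\sigma)$. Let $\tau$ be a template, and let $R\subset S$ be empty or intersecting for $(A,B,\sigma)$. Then
$$Z_t(\tau;R)^2\leq C_1\,Z_{2t}(\pi^*\tau;\pi^{-1}(R))\,Z_{2t}(\bar\pi^*\tau).$$
\end{lemma}

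\begin{proof}
Let $\Phi$ be the set of realisations counted by $Z_t(\tau;R)$. The \emph{key} of $\varphi\in\Phi$ consists of $\varphi|_{S\cap F}$ and, if $R\neq\emptyset$, the value of $\varphi$ on $R$. Put $I=S\cap(A\cup F)$. For a key $k$, let $\cA_k$ be the set of restrictions to $I$ of the members of $\Phi$ with key $k$. Define $\cB_k$ in the same way, using $S\cap(B\cup F)$. By the Cauchy--Schwarz inequality,
\begin{equation} \label{eqn:CS}
|\Phi|^2\leq\Big(\sum_k|\cA_k||\cB_k|\Big)^2\leq\Big(\sum_k|\cA_k|^2\Big)\Big(\sum_k|\cB_k|^2\Big).
\end{equation}

For $f,g\in\cA_k$, let $f*g$ be the map on $\pi^{-1}(S)=I\cup\sigma(S\cap A)$ which equals $f$ on $I$ and $g\circ\sigma$ on $\sigma(S\cap A)$. This map respects the bipartitions, has fibres of size at most $2t$ and is constant on $\pi^{-1}(R)$. It determines $f$ and $g$. It also determines $k$, since $R$ is empty or meets $I$.

Let us see when $f*g$ is a realisation of $\pi^*\tau$. At the vertices of $S\cap A$, condition \eqref{eqn:real} is inherited from $f$, and at their mirror images it is inherited from $g$. By (T1), it also holds at every vertex of $S\cap F$ with no neighbour in $S\cap A$.

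It remains to consider a vertex $w\in S\cap F$ with a neighbour $u\in S\cap A$. This neighbour is unique, so the neighbourhood of $w$ in $\pi^{-1}(S)$ is $N_I(w)\cup\{\sigma(u)\}$. The set $Y=U_w\cup f(N_I(w))$ is typical for $f(w)$. The vertex $g(u)$ is a neighbour of $g(w)=f(w)$ and does not lie in $U_w$. So \eqref{eqn:real} holds at $w$ unless $g(u)$ is one of the vertices $z\in N(f(w))$ for which $Y\cup\{z\}$ is not typical for $f(w)$. By (T3), there are at most $2^{J+d}T$ such vertices, and $f(u)$ is not one of them, as $f(u)\in Y$.

Taking the union over all neighbours $w\in S\cap F$ of $u$, we obtain, for each $f\in\cA_k$ and $u\in S\cap A$, a set $D(f,u)\subset V(G)\setminus\{f(u)\}$ of size at most $b=d2^{J+d}T$ with the following property:
$$\text{if $g(u)\notin D(f,u)$ for all $u\in S\cap A$, then $f*g$ is a realisation of $\pi^*\tau$.}$$
Colour the pairs in $(S\cap A)\times V(G)$ red or blue, independently and uniformly at random. Keep $f\in\cA_k$ if, for every $u\in S\cap A$, the pair $(u,f(u))$ is red and all pairs $(u,z)$ with $z\in D(f,u)$ are blue. Each $f$ is kept with probability at least $q=2^{-h(b+1)}$, so some colouring keeps at least $q|\cA_k|$ maps. If $f$ and $g$ are both kept (possibly $f=g$), then $g(u)\notin D(f,u)$ for all $u$. Summing over $k$, we conclude that
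$$q^2\sum_k|\cA_k|^2\leq n^{-E(\pi^*\tau)}Z_{2t}(\pi^*\tau;\pi^{-1}(R)).$$
By symmetry, $q^2\sum_k|\cB_k|^2\leq n^{-E(\bar\pi^*\tau)}Z_{2t}(\bar\pi^*\tau)$.

Finally, $E(\pi^*\tau)+E(\bar\pi^*\tau)=2E(\tau)$ by the second formula in Definition \ref{def:template}. Indeed, a vertex or edge of $H[S]$ that lies inside $F$ is counted once in each of the two exponents, and any other is counted twice in one of them and not at all in the other. The lemma now follows from \eqref{eqn:CS}, with $C_1=q^{-4}$.
\end{proof}

Combining the last two lemmas, we see that folding preserves the property of being within a constant factor of the maximum.

\begin{corollary} \label{cor:fold}
For every $c>0$ there is $c'=c'(c,H)>0$ such that the following holds when $n$ is sufficiently large in terms of $c$ and $H$. Let $\pi$ be the folding map of a fold, let $\tau$ be a template, and let $R\subset S$ be empty or intersecting for the fold. If $Z_t(\tau;R)\geq cZ^*>0$, then $Z_t(\pi^*\tau;\pi^{-1}(R))\geq c'Z^*$.
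\end{corollary}

\begin{proof}
Let $c'=c^2/(4C_1)$, and take $n$ so large that $2^{h+1}n^{-\delta}\leq\min(1,c')$. By Lemmas \ref{lem:CS} and \ref{lem:removal},
$$(cZ^*)^2\leq C_1\big(Z_t(\pi^*\tau;\pi^{-1}(R))+c'Z^*\big)\cdot 2Z^*,$$
which rearranges to the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $C$ be as in Lemma \ref{lem:edge} and let $n$ be sufficiently large. Suppose that some $n$-vertex $H$-free graph has at least $2Cn^{2-\alpha}$ edges. It has a spanning bipartite subgraph $G$ with at least $Cn^{2-\alpha}$ edges.

Choose a template $\tau_0$ with $Z_t(\tau_0)=Z^*$. By Lemma \ref{lem:edge}, $Z^*>0$ and the vertex set $S$ of $\tau_0$ contains an edge $uv$. By (F1), there are folding maps $\pi_1,\dots,\pi_k$ such that $\pi_1\circ\dots\circ\pi_k$ sends $V(H)$ into $\{u,v\}$. Let $\tau_i=\pi_i^*\tau_{i-1}$ for $1\leq i\leq k$. The vertex set of $\tau_k$ is $(\pi_1\circ\dots\circ\pi_k)^{-1}(S)=V(H)$. Applying Corollary \ref{cor:fold} $k$ times with $R=\emptyset$, we get $Z_t(\tau_k)\geq cZ^*$ for some $c=c(H)>0$.

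The realisations of $\tau_k$ are homomorphisms from $H$ to $G$. As $G$ is $H$-free, none of them is injective. So there is a pair $R_0$ of vertices in the same part of $H$ with $Z_t(\tau_k;R_0)\geq cZ^*/h^2$. Take sets $R_1,\dots,R_m$ as in (F2), and apply Corollary \ref{cor:fold} to the corresponding folds in turn. The number of applications is bounded in terms of $H$, and all the templates involved have vertex set $V(H)$. We end with a template $\tau$ such that $Z_t(\tau;R_m)>0$. But $|R_m|\geq d>t$, so a map whose fibres have size at most $t$ cannot be constant on $R_m$. This contradiction completes the proof.
\end{proof}

\subsection{Hypercubes}

Theorem \ref{thm:cube} follows from Theorem \ref{thm:general} and the next lemma. The folds in its proof are the ones used in \cite{JS24}.

\begin{lemma}
For every $d\geq3$, the hypercube $Q_d$ is foldable.
\end{lemma}

\begin{proof}
For distinct $i,j\in[d]$ and $a,b\in\{0,1\}$, let
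$$A=\{x: (x_i,x_j)=(a,b)\},\qquad B=\{x:(x_i,x_j)=(1-a,1-b)\}.$$
Let $\sigma$ change both $x_i$ and $x_j$ when $x\in A\cup B$, and fix all other vertices. Thus $\sigma$ replaces $(x_i,x_j)$ by $(x_j,x_i)$ if $a\neq b$, and by $(1-x_j,1-x_i)$ if $a=b$, so it is an automorphism. There are no edges between $A$ and $B$, and every fixed vertex has exactly one neighbour in $A$. Hence $(A,B,\sigma)$ is a fold. We write $e_1,\dots,e_d$ for the standard unit vectors.

For (F1), by symmetry it suffices to consider the edge $\{0,e_1\}$. For each pair $i<j$ in turn, apply the folding map that changes $(x_i,x_j)=(1,1)$ to $(0,0)$. These maps never create a $1$, so afterwards every vertex has at most one non-zero coordinate. Then, for each $j\geq2$, apply the folding map that changes $(x_1,x_j)=(0,1)$ to $(1,0)$. Every vertex ends at $0$ or $e_1$.

For (F2), let $R_0=\{u,v\}$. The vertices $u$ and $v$ differ in at least two coordinates, so one of our folds has $u\in A$ and $v\in B$. The set $R_0$ is intersecting for this fold, and $\pi^{-1}(R_0)=\{u,\sigma(u)\}$ is a pair at distance two. By symmetry, we may assume that it is $\{e_1,e_2\}$. For $2\leq k<d$, consider the fold that swaps coordinates $k$ and $k+1$ and has $e_k\in A$. It fixes $e_1,\dots,e_{k-1}$. So $\{e_1,\dots,e_k\}$ is intersecting for it, and the preimage of this set under the folding map is $\{e_1,\dots,e_{k+1}\}$. In this way we reach a set of size $d$.

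For (F3), we prove by induction on $s\geq1$ that, in every dimension $d$, any $s$ vertices in the same part of $Q_d$ have at least $ds-\binom{s+1}2+1$ neighbours. This is clear for $s=1$. If $|P|=s\geq2$, then some coordinate splits $P$ into non-empty sets of sizes $s_0$ and $s_1$, which lie in disjoint copies of $Q_{d-1}$. By convexity, $\binom{s_0+1}2+\binom{s_1+1}2\leq\binom s2+1$. Counting only the neighbours of each set within its own copy, we obtain
\[
|N(P)|\geq(d-1)s-\binom{s_0+1}2-\binom{s_1+1}2+2\geq ds-\binom{s+1}2+1. \qedhere
\]
\end{proof}

\subsection{Middle layer graphs}

In the same way, Theorem \ref{thm:middle} follows from Theorem \ref{thm:general} and the next lemma.

\begin{lemma}
For every $d\geq 3$, the graph $M_d$ is foldable.
\end{lemma}

\begin{proof}
The graph $M_d$ is connected, bipartite and $d$-regular. For distinct $i,j\in[2d-1]$, let $A$ consist of the vertices containing $i$ but not $j$, let $B$ consist of those containing $j$ but not $i$, and let $\sigma$ be induced by the transposition of $i$ and $j$. There are no edges between $A$ and $B$. The only possible neighbour in $A$ of a fixed vertex $Y$ is $Y\cup\{i\}$ if $i,j\notin Y$, and $Y\setminus\{j\}$ if $i,j\in Y$. So $(A,B,\sigma)$ is a fold, whose folding map we denote by $\pi_{ij}$.

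For (F1), by symmetry it suffices to consider the edge joining $[d-1]$ and $[d]$. If $i<j$, then $\pi_{ij}$ either fixes a set or decreases the sum of its elements. The only vertices fixed by all these maps are $[d-1]$ and $[d]$. Hence, running through all of them sufficiently many times sends every vertex to $[d-1]$ or $[d]$.

For (F2), note that complementation is an automorphism exchanging the two parts. So we may assume that $R_0=\{Y,Y'\}$ with $|Y|=|Y'|=d-1$. Choose $i\in Y\setminus Y'$ and $j\in Y'\setminus Y$, and let $K=Y\setminus\{i\}$. Then $R_0$ is intersecting for the corresponding fold, and $\pi_{ij}^{-1}(R_0)=\{K\cup\{i\},K\cup\{j\}\}$. Now take the preimage under $\pi_{jk}$ for each $k\notin K\cup\{i,j\}$ in turn. At each step, all members of the current set other than $K\cup\{j\}$ are fixed by the fold, so the set is intersecting, and its preimage has the additional member $K\cup\{k\}$. We end with a set of size $d+1$.

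Finally, two vertices of $M_d$ have at most one common neighbour. So $|N(P)|\geq d|P|-\binom{|P|}2$ for every set $P$ in one part, which gives (F3).
\end{proof}

\section{Concluding remarks} \label{sec:remarks}

Let $c^*$ be the supremum of the constants $c$ such that $\ex(n,Q_d)=O_d(n^{2-c/d})$ for all sufficiently large $d$. Theorem \ref{thm:cube} and the deletion method show that $5/4\leq c^*\leq 2$. We expect that $c^*=2$, but we have not proved this. There is a natural candidate for a precise upper bound.

\begin{question}
Is it true that $\ex(n,Q_d)=O_d(n^{2-\frac{2}{d+2}})$ for all $d\geq2$?
\end{question}

For $d=2$ this is the classical bound for the $4$-cycle, and for $d=3$ it is the theorem of Erd\H os and Simonovits \cite{ES70}. The exponent is suggested by viewing $Q_d$ as a $4$-cycle in an auxiliary graph whose vertices are the copies of $Q_{d-2}$. In a random graph of density $p$, this auxiliary graph has about $N=n^{2^{d-2}}p^{(d-2)2^{d-3}}$ vertices and density $p^{2^{d-2}}$. That density exceeds $N^{-1/2}$ exactly when $p>n^{-2/(d+2)}$. The difficulty is to ensure that the four small cubes are vertex-disjoint.

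Our argument loses in two places. A root is only guaranteed to multiply the exponent in the number of possible images by $1-1/d$, whereas in a random graph it would subtract $\alpha$ from it. Moreover, part of this gain is spent on decreasing the weights $\gamma_j$ as roots accumulate. It seems that a new idea is needed to avoid these losses.

The term $d^{-3/2}$ comes from balancing the cost of fixing the image of a fibre against the overlaps between the neighbourhoods of its vertices. We have not optimised its coefficient. It would be interesting to improve Theorem \ref{thm:JS} for all $d\geq4$. Also, Janzer and Sudakov obtained a supersaturation result at the density of Theorem \ref{thm:JS}. Our proof does not give one, since Lemma \ref{lem:typical} uses the assumption that the host graph is $H$-free.

\end{document}
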